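\documentclass[notitlepage,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\HH{\mathbb H}
\def\f{\varphi}
\def\vt{\vartheta}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cB{\mathcal B}
\def\dm{\,d\mathfrak m}
\def\ird{\int\limits_{\R^d}}
\def\div{{\rm div}}
\def\rmH{{\rm H}}
\def\proof{\noindent{\textbf{Proof. }}}
\def\QED{\hfill{$\square$}\goodbreak\medskip}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\begin{document}

\title{Exact symmetry thresholds for Hardy--Sobolev inequalities\\ with cylindrical and mixed weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\small {\bf Abstract.} We find the exact threshold for symmetry breaking, and the best constants up to that threshold, in two families of Hardy--Sobolev inequalities whose weights vanish on a subspace of codimension at least two. The first family has purely cylindrical weights and is settled in every dimension and codimension. The second one has mixed cylindrical and spherical weights.}

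\section{Introduction}

We are concerned with best constants and extremal functions in the inequalities
\begin{equation}
\label{eq:general}
S\,\Big(\ird |y|^{a'}|z|^{-b'}|u|^q\,dz\Big)^{\frac2q}\le \ird |y|^a|z|^{-b}|\nabla u|^2\,dz ,
\end{equation}
where $z=(x,y)\in\R^{d-k}\times\R^k$. Throughout the paper $2\le k<d$ and $a>0$. Invariance under dilations forces $d+a'-b'=q\rmH_{a,b}$, where
$$
\rmH_{a,b}=\frac{d+a-2-b}{2}
$$
is assumed to be positive. Extremals are sought in the completion of $C^\infty_c(\R^d)$ with respect to the right hand side of (\ref{eq:general}), which is the energy of a degenerate operator of the kind studied in \cite{FKS, CS, STV}.

For $q=2$ and $a'=a$ one has the Hardy inequality of Cora, Musina and Nazarov \cite{CMN}. Its best constant $\rmH_{a,b}^2$ is not achieved, and it can be computed by using radial functions only. For $q>2$, the validity of (\ref{eq:general}) and the existence of extremals are discussed in \cite{CMN2}. The computation of the best constant then depends on deciding when extremals are as symmetric as the weights.

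For spherical weights the answer is known. Felli and Schneider \cite{FS} found the parameters for which the radial solution is linearly unstable, and Dolbeault, Esteban and Loss \cite{DEL} proved symmetry for all the remaining ones. We refer to \cite{FLZ} for the $L^p$ version of this theorem, and to \cite{Pa} for monomial weights.

Much less is known for Maz'ya's inequality \cite[Chapter 2]{Ma}, that is, for $b=b'=0$. Gazzini and Musina \cite{GM} proved cylindrical symmetry for $2-k<a\le0$, and symmetry breaking for $a$ large. We close the gap in the case $a'=a-1$:
\begin{equation}
\label{eq:Mazya}
M_a\Big(\ird |y|^{a-1}|u|^q\,dz\Big)^{\frac2q}\le \ird |y|^a|\nabla u|^2\,dz,\qquad q=\frac{2(d+a-1)}{d+a-2}.
\end{equation}
Up to a constant factor, the Euler--Lagrange equation is solved by
$$
U_a(x,y)=\big((1+|y|)^2+|x|^2\big)^{-\frac{d+a-2}{2}}.
$$
For $a=0$ this is the extremal found by Mancini, Fabbri and Sandeep \cite{MFS}; see \cite{LM} for the $p$-Laplacian. Put
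$$
a_*=(k-1)\,\frac{\sqrt{4d(k-1)+1}+2d-1}{\sqrt{4d(k-1)+1}+2k-3}.
$$

\begin{Theorem}
\label{T:cyl}
The function $U_a$ is an extremal for (\ref{eq:Mazya}) if and only if $a\le a_*$. In this case it is the only one, up to constant factors, dilations and translations in $x$, and
$$
M_a=(d+a-2)(k+a-1)\bigg(\frac{2\pi^{\frac d2}\,\Gamma(\frac{d+k}{2}+a-1)\,\Gamma(k+a-1)}{\Gamma(\frac k2)\,\Gamma(d+k+2a-2)}\bigg)^{\frac1{d+a-1}}.
$$
If $a>a_*$, then no extremal is radially symmetric in $y$.
\end{Theorem}

For instance, if $|y|$ is the distance from a line in $\R^3$, then symmetry breaks exactly when $a>\frac{2+\sqrt{13}}{3}$. Since $a_*>k-1$, the exponent $a=1$ always falls in the symmetric range.

\begin{Corollary}
The function $U_1$ minimizes $\int_{\R^d}|y||\nabla u|^2dz$ among the functions having the same norm in $L^{\frac{2d}{d-1}}(\R^d)$. In particular, for $d=3$, $k=2$ the inequality
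$$
\Big(2\pi\int\limits_{\R^3}|u|^3\,dz\Big)^{\frac23}\le\int\limits_{\R^3}|y||\nabla u|^2\,dz
$$
holds with a sharp constant.
\end{Corollary}

We now turn to mixed weights, and precisely to the nonlinear counterpart of the Hardy inequality in \cite{CMN}:
\begin{equation}
\label{eq:mixed}
S_{a,b}(q)\Big(\ird |y|^{a}|z|^{q\rmH_{a,b}-d-a}|u|^q\,dz\Big)^{\frac2q}\le \ird |y|^a|z|^{-b}|\nabla u|^2\,dz,\quad 2<q<\frac{2(d+a)}{d+a-2}.
\end{equation}
The best radial function is
$$
U_{a,b,q}(z)=\big(1+|z|^{(q-2)\rmH_{a,b}}\big)^{-\frac{2}{q-2}}.
$$
Without the cylindrical weight it would be an extremal for every $b\ge0$, by Schwarz symmetrization. This fails for $a>0$. Let $\gamma\in(0,1)$ be the root of
\begin{equation}
\label{eq:gamma}
\gamma(\gamma+k+a-2)=k-1 .
\end{equation}

\begin{Theorem}
\label{T:mixed}
Let $b\ge0$ and $d-k\ge1+100\min\{a,k-1\}$. Then $U_{a,b,q}$ is an extremal for (\ref{eq:mixed}) if and only if
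\begin{equation}
\label{eq:FS}
\frac{q^2-4}{4}\,\rmH_{a,b}^2\le k-1+(d-k)\gamma .
\end{equation}
In this case it is the only one, up to constant factors and dilations, and
$$
S_{a,b}(q)=\frac q2\,\rmH_{a,b}^2\bigg(\frac{2\,{\rm B}(\frac12,\frac q{q-2})}{(q-2)\rmH_{a,b}}\int\limits_{\S^{d-1}}|\Pi\sigma|^a\,d\sigma\bigg)^{\frac{q-2}{q}}.
$$
If (\ref{eq:FS}) fails, then no extremal is radial.
\end{Theorem}

Theorem \ref{T:mixed} covers every $a>0$ if $d\ge101k-99$, and small values of $a$ as soon as $d\ge k+2$. We did not try to optimize the constant $100$. Our proof does not give the sufficiency of (\ref{eq:FS}) for $b<0$ or in the remaining dimensions. Nor does it give the threshold in Maz'ya's inequality for general $a'$, when the symmetric solution is not explicit.

Both theorems are reduced to one inequality on a sphere with a cylindrical weight. We start from the integral identity of Obata type used in \cite{GS, BVV, DEL}. In those papers the identity is combined with a lower bound for the Ricci curvature of the underlying compact manifold. At our thresholds no such bound exists, because the Bakry--\'Emery curvature tends to $-\infty$ near $\{y=0\}$. Moreover, the Hessian of the unstable mode is not a multiple of the metric, so the usual squares cannot be dropped without losing sharpness. We complete different squares, that vanish on the unstable mode. This creates cubic terms with no sign, which we absorb by means of a multiplier solving a linear ordinary differential equation.

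\medskip
Section \ref{S:preliminary} contains the analysis on the weighted sphere, whose core is Lemma \ref{L:key}. The two theorems are proved in Section \ref{S:proofs}.

\bigskip
{\small\noindent
{\bf Notation.} As in \cite{CMN}, $\Pi$ is the orthogonal projection $(x,y)\mapsto y$. In the statements above $\Gamma$ and ${\rm B}$ are Euler's functions; from now on $\Gamma$ stands for the carr\'e du champ. The letter $C$ denotes positive constants that may change from line to line.}

\section{Preliminaries}
\label{S:preliminary}

Fix integers $m\ge1$, $j\ge2$ and real numbers $\gamma,\kappa,\mu$ such that
\begin{equation}
\label{eq:standing}
0<\gamma\le1,\qquad \kappa>1,\qquad m\le\gamma\kappa\le\mu .
\end{equation}
We put
$$
\delta=1-\gamma,\qquad D=\kappa+j,\qquad n=D-1,\qquad e=\frac{j-1}{n}=1-\frac\kappa n,\qquad \lambda=\gamma D .
$$
Let $\S$ be the round $m$-dimensional sphere whose first positive eigenvalue is $\mu$. Its Ricci curvature is $\frac{m-1}{m}\mu$. In this section $\nabla$ and $\Delta$ act on the variable $\omega\in\S$, and $\omega_1$ is a first eigenfunction.

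For $\vt\in(0,\frac\pi2)$ we write $s=\sin\vt$, $c=\cos\vt$. We endow $\cM=(0,\frac\pi2)\times\S$ with the metric $d\vt^2+s^2g_\S$, and with the probability measure $d\mathfrak m$ proportional to $s^{\kappa+\delta}c^{j-1}d\vt d\omega$. The weighted Laplacian is
$$
\cL=\partial_\vt^2+\frac hs\,\partial_\vt+\frac1{s^2}\Delta,\qquad h=(\kappa+\delta)c-(j-1)\frac{s^2}{c}=\delta c+n\Big(c-\frac ec\Big).
$$
As usual, $\Gamma(P,Q)$ is the scalar product of the gradients, $\Gamma(P)=\Gamma(P,P)$ and $\Gamma_2(P)=\frac12\cL\Gamma(P)-\Gamma(P,\cL P)$. If $-\Delta\phi=\mu'\phi$, then
\begin{equation}
\label{eq:power}
\cL(s^\beta\phi)=\Big(\frac{\beta(\beta+\kappa-\gamma)-\mu'}{s^2}-\beta(\beta+D-\gamma)\Big)s^\beta\phi .
\end{equation}
In particular, $s^\gamma\omega_1$ is an eigenfunction of $-\cL$ with eigenvalue $\lambda$ when $\gamma\kappa=\mu$.

We will use twice the following formula, which is a direct computation. Let $\cL_0$ be a weighted Laplacian with forms $\Gamma^0,\Gamma^0_2$. Let $\psi$ and $\f>0$ be functions of an additional real variable, and put $\rho=\f'/\f$. For the operator $P\mapsto P''+\psi P'+\f^{-2}\cL_0P$ one has
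\begin{equation}
\label{eq:warped}
\Gamma_2(P)=(P'')^2-\psi'(P')^2+\frac{2\rho P'\cL_0P+2\Gamma^0(P'-\rho P)-(\rho'+\psi\rho)\Gamma^0(P)}{\f^2}+\frac{\Gamma^0_2(P)}{\f^4}.
\end{equation}

Given a positive function $P$ on $\cM$ and an exponent $\ell>0$, we set $\ell'=1+\frac1\ell$ and
\begin{gather*}
X=s^2P_{\vt\vt},\quad Y=sP_\vt,\quad Z=\Delta P,\quad f=\nabla P,\quad H=\nabla^2P-\frac Zm g_\S,\\
L=s^2\cL P=X+hY+Z,\qquad A=\frac{\ell Y^2}{P},\quad B=\frac{\ell|f|^2}{P},\quad W=\frac{\ell Yf}{P}.
\end{gather*}
Notice that $|W|^2=AB$ and $W\cdot f=YB$. The first lemma concerns a single fiber; similar computations appear in \cite{BVV, DEL}.

\begin{Lemma}
\label{L:fiber}
Let $P>0$ be smooth on $\S$, and let $\eps,t\ge0$ satisfy $m(\eps+t)\le2$. Then
$$
\int\limits_\S P^{-\ell}\big(|H|^2+\eps(Z^2-\mu|f|^2)+tZB\big)d\omega\ge\Big(\frac\eps{12}+\frac t3\Big)\int\limits_\S P^{-\ell}B^2d\omega .
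$$
\end{Lemma}

\proof
Let $\phi$ be a function of $P$ such that $\nabla\phi=P^{-\ell/2}f$. The inequality $\int(\Delta\phi)^2\ge\mu\int|\nabla\phi|^2$ reads
$$
\int\limits_\S P^{-\ell}(Z^2-\mu|f|^2)\,d\omega\ge\int\limits_\S P^{-\ell}\Big(ZB-\frac{B^2}4\Big)d\omega .
$$
Let $B_0$ be the trace free part of $\ell f\otimes f/P$, so that $|B_0|^2=\frac{m-1}{m}B^2$. By integrating $\div(P^{-\ell}Bf)$ we get
$$
\int\limits_\S P^{-\ell}ZB\,d\omega=\frac{m}{m+2}\int\limits_\S P^{-\ell}\big(\ell'B^2-2H\cdot B_0\big)d\omega .
$$
Finally, for $t'=\eps+t\le\frac2m$ we have
$$
|H|^2+\frac{mt'}{m+2}(B^2-2H\cdot B_0)\ge t'\Big(\frac m{m+2}-\frac{2(m-1)}{(m+2)^2}\Big)B^2\ge\frac{t'}3B^2,
$$
and the conclusion follows.
\QED

We call $P$ {\it admissible} if it is smooth on $(0,\frac\pi2]\times\S$, $P_\vt=0$ for $\vt=\frac\pi2$, both $P$ and $1/P$ are positive and bounded, and
$$
|X|+|Y|+|\nabla Y|+|f|+|\nabla^2P|=O(s^\beta)\qquad\text{for every }\beta<\gamma .
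$$
By (\ref{eq:standing}) we have $\gamma+\kappa>2$. Therefore
\begin{equation}
\label{eq:beta}
2\beta+\kappa+\delta>3\qquad\text{for $\beta$ close to $\gamma$.}
\end{equation}
This makes all the integrals below absolutely convergent, and all boundary terms at $\vt=0$ vanish. There are no boundary terms at $\vt=\frac\pi2$, since $j\ge2$ and $Y/c$ is bounded. Put
$$
\cB_M(P)=\Gamma_2(P)-\frac1M(\cL P)^2-\frac{M-1}{M}\lambda\,\Gamma(P).
$$

\begin{Lemma}
\label{L:key}
Assume (\ref{eq:standing}) and one of the following conditions:
\begin{itemize}
\item[$i)$] $\gamma=1$;
\item[$ii)$] $\gamma<1$, $\gamma\kappa=4m$ and $(\kappa+2)\delta\le(j-1)\gamma$;
\item[$iii)$] $\gamma<1$, $\gamma\kappa=m$ and $100m\delta\le j-1$.
\end{itemize}
Let $\ell>0$, $M>D$. Then $\int_\cM P^{-\ell}\cB_M(P)\dm>0$ for any nonconstant admissible function $P$.
\end{Lemma}

\proof
We write $F\simeq F_1$, respectively $F\succeq F_1$, if $\int_\cM P^{-\ell}s^{-4}(F-F_1)\dm$ is zero, respectively nonnegative. Integration by parts in $\vt$ gives
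$$
s\,\partial_\vt F+\Big(h-3c-\frac{\ell Y}{P}\Big)F\simeq0 .
$$
We apply this rule to $F=\delta c(Y^2+|f|^2)$, $F=Y(A+B)$ and $F=\nu YA$, where $\nu=\nu(\vt)$ and $s\nu'$ are bounded. Since $s\partial_\vt Y=X+cY$ and $s\partial_\vt f=\nabla Y$, we find that $\cN_1\simeq\cN_2\simeq\cN_3\simeq0$, where
\begin{align*}
\cN_1&=2\delta c(XY+f\cdot\nabla Y)+\delta(hc-1)(Y^2+|f|^2)-2\delta c^2|f|^2-\delta cY(A+B),\\
\cN_2&=X(3A+B)+2W\cdot\nabla Y+hY(A+B)-2cYB-\ell'A(A+B),\\
\cN_3&=3\nu XA+(s\nu'+h\nu)YA-\ell'\nu A^2 .
\end{align*}
Up to the factor $P^{-\ell}$, the divergences on $\S$ of $P^{-\ell}Yf$ and $P^{-\ell}Af$ are
$$
\cN_4=YZ+f\cdot\nabla Y-YB,\qquad \cN_5=AZ+2W\cdot\nabla Y-\ell'AB .
$$
Hence $\cN_4\simeq\cN_5\simeq0$, also after multiplication by bounded functions of $\vt$.

We introduce the quantities
$$
\xi=X-\frac{hY+Z}{n}+\frac Dn\delta cY,\qquad \eta=\frac Yc+\frac Z\kappa,\qquad \zeta=\nabla Y-\gamma cf ,
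$$
which vanish on $s^\gamma\omega_1$ if $\gamma\kappa=\mu$. They satisfy
\begin{equation}
\label{eq:XL}
\begin{gathered}
X=\xi+(1-e)\eta-\Big(\delta c+\frac{s^2}c\Big)Y,\qquad L=\xi+D(1-e)\eta-D\frac{s^2}cY,\\
DX-L=n\xi-D\delta cY .
\end{gathered}
\end{equation}

\noindent{\it Step 1: the quadratic terms.}
By (\ref{eq:warped}),
\begin{multline*}
s^4\cB_D(P)=X^2+\Big(\kappa+\delta+(j-1)\frac{s^2}{c^2}\Big)Y^2+2cYZ+2|\nabla Y-cf|^2+(1-hc)|f|^2\\
+\Gamma_2^\S(P)-\frac{L^2}{D}-n\gamma s^2(Y^2+|f|^2),
\end{multline*}
where $\Gamma_2^\S(P)=|H|^2+\frac1mZ^2+\frac{m-1}m\mu|f|^2$. Put $K=e+\delta c^2$. We claim that
\begin{equation}
\label{eq:step1}
s^4\cB_D(P)+\cN_1+2\delta c\,\cN_4=\frac nD\xi^2+\kappa K\eta^2+2|\zeta|^2+\mathcal T-\delta cY(A+3B),
\end{equation}
where
$$
\mathcal T=\Gamma_2^\S(P)-\gamma\kappa|f|^2-\frac{1+\delta c^2}{\kappa}\big(Z^2-\gamma\kappa|f|^2\big).
$$
Indeed, the cubic terms agree, and $\frac nD\xi^2+2|\zeta|^2$ accounts for all the terms containing $X$ or $\nabla Y$. Subtract these two squares and $\Gamma_2^\S(P)$ from the left hand side. Using $h-\delta c=n(c-e/c)$, we see that the coefficients of $Y^2$, $YZ$, $Z^2$ and $|f|^2$ become, in this order,
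\begin{gather*}
\kappa+\delta+(j-1)\frac{s^2}{c^2}-n\gamma s^2+\delta(hc-1)-\delta^2c^2-\frac{(h-\delta c)^2}{n}=\frac{\kappa K}{c^2},\\
2(1+\delta)c-\frac{2(h-\delta c)}{n}=\frac{2K}{c},\qquad\qquad -\frac1n=\frac K\kappa-\frac{1+\delta c^2}{\kappa},\\
2(1-\gamma^2)c^2+\gamma(1-hc)-n\gamma s^2-2\delta c^2=\gamma(1+\delta c^2-\kappa).
\end{gather*}
This proves (\ref{eq:step1}). Thanks to (\ref{eq:standing}) we also have
\begin{equation}
\label{eq:T}
\mathcal T\ge|H|^2+\eps(Z^2-\mu|f|^2),\qquad \eps:=\frac1m-\frac{1+\delta c^2}{\kappa}\ge0 .
\end{equation}

\noindent{\it Step 2: from $D$ to $M$.}
Let $\phi$ be a function of $P$ such that $d\phi=P^{-\ell/2}dP$. Step 1 applies to $\phi$ with the exponent $0$ in place of $\ell$. Then there are no cubic terms, and we get $\int\cB_D(\phi)\dm\ge0$. Since $\int\Gamma_2(\phi)\dm=\int(\cL\phi)^2\dm$, this means that $\int(\cL\phi)^2\dm\ge\lambda\int\Gamma(\phi)\dm$, that is,
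$$
L^2-\lambda s^4\Gamma(P)\succeq L(A+B)-\frac14(A+B)^2 .
$$
Put $\tau=\frac{1-D/M}{D+2}$, so that $0<\tau<\frac1{n+3}<\frac15$. We infer that
\begin{equation}
\label{eq:step2}
s^4\cB_M(P)\succeq s^4\cB_D(P)+\tau\,\frac{D+2}{D}\Big(L(A+B)-\frac14(A+B)^2\Big).
\end{equation}
Next,
$$
L(A+B)-\cN_2-\cN_5=\ell'(A^2+2AB)+ZB-2XA-4W\cdot\nabla Y+2cYB .
$$
We add $\frac2DL(A+B)$ to both sides, and use (\ref{eq:XL}) together with
\begin{equation}
\label{eq:subst}
W\cdot\nabla Y=W\cdot\zeta+\gamma cYB,\qquad \frac Yc=\eta-\frac Z\kappa .
\end{equation}
The result is
\begin{multline}
\label{eq:step2bis}
\frac{D+2}{D}L(A+B)\simeq\ell'(A^2+2AB)+\frac{\kappa+2}{\kappa}ZB+2\delta cY(A+2B)\\
-\frac2D\xi(nA-B)-2e\eta B-4W\cdot\zeta .
\end{multline}

\noindent{\it Step 3: the cubic terms.}
Formulae (\ref{eq:step1}), (\ref{eq:step2}) and (\ref{eq:step2bis}) leave us with the terms
$$
-(1-2\tau)\delta cYA-(3-4\tau)\delta cYB .
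$$
Let $\Lambda\in\{2,4\}$, to be chosen later, and put
$$
R=\Lambda\kappa-(\kappa-2\delta)c^2+(j+2)s^2,\qquad
\nu(\vt)=(1-2\tau)\delta\int\limits_\vt^{\pi/2}\cot t\,\exp\Big(-\int\limits_\vt^t\frac{R}{sc}\Big)dt .
$$
Then $sc\,\nu'=R\nu-(1-2\tau)\delta c^2$. Since $R\ge(\Lambda-1)\kappa$ and the cosine is decreasing, we have
\begin{equation}
\label{eq:nu}
0\le\kappa\nu\le\frac{\delta c^2}{\Lambda-1},
\end{equation}
and $s\nu'$ is bounded. By (\ref{eq:XL}) and the equation for $\nu$,
$$
-(1-2\tau)\delta cYA-\cN_3=\ell'\nu A^2-3\nu\xi A-\frac{3\kappa\nu}{n}\eta A-\Lambda\kappa\nu\,\frac YcA .
$$
We subtract $\Lambda\nu\cN_5$ and use (\ref{eq:subst}) to eliminate $YA$, $YB$ and $W\cdot\nabla Y$. With
$$
G=c^2\big((3-4\tau)\delta+2\gamma\Lambda\nu\big),
$$
and recalling that $\ell'>1$, we arrive at
\begin{align*}
s^4\cB_M(P)\succeq{}&\frac nD\xi^2-\xi\Big[\Big(3\nu+\frac{2n\tau}{D}\Big)A-\frac{2\tau}DB\Big]+2|\zeta|^2-2(\Lambda\nu+2\tau)W\cdot\zeta\\
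&+\kappa K\eta^2-\eta\Big[\Big(\Lambda+\frac3n\Big)\kappa\nu A+(G+2e\tau)B\Big]+\mathcal T+\frac{G+(\kappa+2)\tau}{\kappa}ZB\\
&+(\nu+\tau)A^2+(\Lambda\nu+2\tau)AB-\frac{D+2}{4D}\tau(A+B)^2 .
\end{align*}
Let $t$ be the coefficient of $ZB$. Since $(\kappa+2)\tau\le1$ and $\frac1\kappa\le\frac m\kappa\le\gamma$, from (\ref{eq:nu}) we get
$$
m(\eps+t)\le1+\gamma\delta(2+4\gamma^2)\le2 .
$$
Thus we can use (\ref{eq:T}) and Lemma \ref{L:fiber} on each fiber. Then we minimize pointwise with respect to $\xi,\eta,\zeta$, and discard the nonnegative multiple of $AB$ that comes from the minimization in $\xi$. As $e\le K$, we obtain
\begin{equation}
\label{eq:quartic}
s^4\cB_M(P)\succeq Q_1A^2+Q_2AB+Q_3B^2,
\end{equation}
where $Q_i=\nu\alpha_i+\tau\alpha_i'$ for $i=1,2$,
\begin{align*}
\alpha_1&=1-\Big(\Lambda+\frac3n\Big)^2\frac{\kappa\nu}{4K}-\frac{9D}{4n}\nu, &
\alpha_1'&=\frac34-\frac1{2D}-\tau-3\nu,\\
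\alpha_2&=\Lambda-\Big(\Lambda+\frac3n\Big)\frac{G}{2K}-\frac{\Lambda^2}{2}\nu, &
\alpha_2'&=\frac32-\frac1D-2\tau-\Big(3\Lambda+\frac3n\Big)\nu,
\end{align*}
and
$$
\kappa Q_3=\frac1{12}\Big(\frac\kappa m-1-\delta\Big)+\frac{\kappa+2}{12}\tau-G\Big(\frac G{4K}-\frac13+\frac{e\tau}{K}\Big).
$$
To get $Q_3$ we used $\kappa\le D-2$ and $\tau<\frac1D$ in the estimate
$$
\frac{\kappa+2}{3}\tau-\frac{D+2}{4D}\kappa\tau-\Big(\frac{\kappa}{nD}+\frac{e^2}{K}\Big)\tau^2
\ge\frac{\kappa\tau}{12}+\tau\Big(\frac23-\frac\kappa{2D}-\tau\Big)\ge\frac{\kappa+2}{12}\tau .
$$

\noindent{\it Step 4: the quartic terms.}
It remains to show that the right hand side of (\ref{eq:quartic}) is positive unless $A=B=0$. Since $n>2$ and $\Lambda\le4$, we have
\begin{equation}
\label{eq:prime}
\alpha_1',\alpha_2'>0\qquad\text{if $\nu\le\tfrac1{18}$, \ or if $\nu\le\tfrac1{12}$ and $n\ge6$.}
\end{equation}
Put $\chi=\delta c^2/K\le\frac{\delta}{e+\delta}$. If $\Lambda=4$, then (\ref{eq:nu}) gives
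\begin{equation}
\label{eq:four}
\alpha_1\ge1-\frac43\Big(1+\frac3{4n}\Big)^2\chi-\frac{9D}{4n}\nu,\qquad
\frac{\alpha_2}{4}=1-\Big(1+\frac3{4n}\Big)\frac G{2K}-2\nu .
\end{equation}

In case $i)$ we have $\nu=G=0$, and $Q_1,Q_2,Q_3$ are positive.

\medskip
In case $ii)$ we take $\Lambda=4$. We have $n\ge5$ and $(n+2)\delta\le j-1$. Therefore
$$
\Big(1+\frac1n\Big)\chi\le\frac12,\qquad \nu\le\frac{\gamma\delta}{12}\le\frac1{48},\qquad G\le\Big(3+\frac23\gamma^2\Big)\delta c^2,\qquad \tau\le\frac18 .
$$
By (\ref{eq:four}), $\alpha_1\ge1-\frac{23}{30}-\frac{9}{160}>0$ and $\frac{\alpha_2}4\ge\frac14-\frac{\gamma^2}{6}-\frac{\gamma\delta}{6}>0$. Further, $\frac\kappa m\ge4+4\delta$, $\frac GK\le\frac{11}6$ and $\gamma^2\delta\le\frac4{27}$, whence
$$
\kappa Q_3\ge\frac{1+\delta}{4}-\frac{11}{72}\delta(1+2\gamma^2)-\frac43\tau\ge\frac14-\frac{11}{243}-\frac16>0 .
$$
In view of (\ref{eq:prime}), the three coefficients are positive again.

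\medskip
In case $iii)$ we put $r=\delta+\frac1{100\gamma}$. The assumptions give $n\ge100r$ and $\frac\delta e\le r$. Thus
$$
\chi\le\frac{r}{1+r},\qquad \frac{\chi}{n}\le\frac rn\le\frac1{100},\qquad \tau\le\frac1{100r+3},\qquad \frac\kappa m-1-\delta=\frac{\delta^2}{\gamma}.
$$

Assume first that $\gamma<\frac1{50}$, and take $\Lambda=2$. Then $\nu,\tau,\frac1n\le\gamma$, $1-\chi\ge20\gamma$ and $G\le3.01\,\delta c^2$. We estimate
\begin{gather*}
\alpha_1\ge1-\Big(1+\frac{3\gamma}2\Big)^2\chi-\frac94(1+\gamma)\gamma\ge14\gamma,\qquad
\alpha_2\ge2-3.01\Big(1+\frac{3\gamma}2\Big)-2\gamma\ge-\frac65,\\
\kappa Q_3\ge\frac{\delta^2}{12\gamma}-\frac43\ge\frac1{20\gamma}.
\end{gather*}
By (\ref{eq:prime}) and since $\kappa\nu\le1$, we have $Q_1>0$, $4Q_1Q_3>\frac{14}5\nu^2$ and $Q_2\ge-\frac65\nu$, which is enough.

Finally, let $\gamma\ge\frac1{50}$ and take $\Lambda=4$. Now $\nu\le\frac{\gamma\delta}{3}$ and $G\le g\delta c^2$, where $g=3+\frac83\gamma^2\le\frac{17}3$. Either $\delta\le\frac16$ or $n\ge6$, so (\ref{eq:prime}) applies. We have
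$$
\chi\le\frac{1+r}{4}=\frac12-\frac\gamma4+\frac1{400\gamma},\qquad \gamma\chi\le\gamma r\le0.26 .
$$
Hence $\frac43\chi\le\frac56-\frac\gamma3$ and $\frac{g\chi}2\le\frac34+\frac3{800\gamma}$. Using also $\frac\chi n,\frac\delta n\le\frac1{100}$, from (\ref{eq:four}) we infer
\begin{align*}
\alpha_1&\ge\frac16-\gamma\Big(\frac5{12}-\frac{3\gamma}4\Big)-0.04\ge\frac16-0.06-0.04>0,\\
\frac{\alpha_2}4&\ge\frac14-\Big(\frac3{800\gamma}+\frac23\gamma\delta\Big)-0.03\ge\frac14-0.21-0.03>0
\end{align*}
(for the last bracket, consider $\gamma\le\frac1{10}$ and $\gamma\ge\frac1{10}$ separately). Thus $Q_1,Q_2>0$. To handle $Q_3$ we write
$$
12\kappa Q_3>\frac{\delta^2}{\gamma}-\frac{GE}{1+r},\qquad E=(5+8\gamma^2)r-4+T,\qquad T=12\tau(1+r).
$$
It suffices to check that $g\gamma E\le\delta(1+\delta)$. Since $8\gamma\delta\le2$, we have
$$
\gamma E\le(1+T)\gamma-2.92\gamma^2+0.05 .
$$
If $r\le\frac1{10}$, then $E\le1.3-4+2.64<0$. If $r\ge\frac1{10}$ and $\gamma\ge\frac34$, then $T\le1.02$, and $E<0$ again. If $\gamma\le\frac34$, then $r\ge\frac14$, $T\le0.54$, $g\le\frac92$, and
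$$
\delta(1+\delta)-\frac92\big(1.54\gamma-2.92\gamma^2+0.05\big)=14.14\gamma^2-9.93\gamma+1.775>0,
$$
because the discriminant is negative. The lemma is proved.
\QED

The next result will be used to check that minimizers are admissible.

\begin{Lemma}
\label{L:decay}
Let $w$ be smooth on $\cM$, with $|w|+|\cL w|\le1$, and let $0<\beta<\gamma$. Then $|w-w_0|\le Cs^\beta$ for some $w_0\in\R$, where $C$ does not depend on $w$.
\end{Lemma}

\proof
It is enough to consider $\vt<\vt_0$, with $\vt_0$ small. Take a hemisphere $\S_+\subset\S$, and let $\tilde w$ be obtained from $w$ by reflection across $\partial\S_+$. Let $\phi>0$ be the first Dirichlet eigenfunction of a slightly larger cap, with eigenvalue $\mu'>\beta(\beta+\kappa-\gamma)$. By (\ref{eq:power}), $\cL(s^\beta\phi)\le-C^{-1}$ on $(0,\vt_0)\times\S_+$. Moreover $\cL\log s>0$ there, because $\kappa>\gamma$. The maximum principle gives
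$$
|w-\tilde w|\le Cs^\beta\phi-t\log s\qquad\text{for any }t>0 .
$$
Any two points of $\S$ are exchanged by a reflection. Hence the oscillation of $w(\vt,\cdot)$ does not exceed $Cs^\beta$.

The mean value $\overline w(\vt)$ satisfies $|(s^{\kappa+\delta}c^{j-1}\overline w')'|\le s^{\kappa+\delta}$. As $\overline w$ is bounded and $\kappa+\delta>1$, the limit of $s^{\kappa+\delta}\overline w'$ at $0$ must vanish. Thus $|\overline w'|\le Cs$, and we are done.
\QED

We recall the identity of Obata type from \cite{GS, BVV, DEL}. It holds for any weighted Laplacian $\cL$. Let $q>2$, $N=\frac{2q}{q-2}$, and let $w>0$ solve
\begin{equation}
\label{eq:EL}
-\cL w=\frac{\lambda'}{q-2}(w^{q-1}-w).
\end{equation}
Then $P=w^{-\frac2{N-2}}$ satisfies $P\cL P-\frac N2\Gamma(P)=\frac{\lambda'}2(1-P^2)$. By differentiating this equation one gets
\begin{equation}
\label{eq:Obata}
\div_{\mathfrak m}\big(P^{1-N}J\big)=P^{1-N}\Big(\Gamma_2(P)-\frac1N(\cL P)^2-\frac{N-1}{N}\lambda'\,\Gamma(P)\Big),
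\end{equation}
where $J=\frac12\,{\rm grad}\,\Gamma(P)-\frac1N\cL P\,{\rm grad}\,P$, and $\div_{\mathfrak m}$ is the weighted divergence.

Functions on $\cM$ can be seen as functions on the unit sphere of $\R^j\times\R^{m+1}$ that are radial in the first variable. The metric of $\cM$ is comparable with the round one, and $d\mathfrak m$ corresponds to a multiple of $|\Pi\sigma|^{\kappa+\delta-m}d\sigma$. Nonnegative powers of the distance from a subspace are $2$-admissible weights, so that the local boundedness estimates and the Harnack inequality of \cite{FKS, HKM} are available. Let $H^1(\cM)$ be the corresponding Sobolev space. By Maz'ya's inequality \cite[Chapter 2]{Ma}, it is compactly embedded into $L^q(\cM)$ if $N>D+\delta$.

\begin{Corollary}
\label{C:sphere}
Under the assumptions on $m,j,\gamma,\kappa,\mu$ in Lemma \ref{L:key}, let $q>2$, $\frac{2q}{q-2}>D+\delta$ and $0<\lambda'\le\lambda$. Then
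$$
\Big(\int\limits_\cM|w|^q\dm\Big)^{\frac2q}\le\int\limits_\cM\Big(\frac{q-2}{\lambda'}\,\Gamma(w)+w^2\Big)\dm\qquad\text{for any }w\in H^1(\cM),
$$
with equality only for constant functions.
\end{Corollary}

\proof
By compactness, the ratio of the right hand side to the left hand side has a minimizer. Up to a factor, any minimizer $w$ is a solution to (\ref{eq:EL}), bounded and bounded away from $0$, and smooth for $\vt>0$. Lemma \ref{L:decay} and interior estimates on balls of radius comparable with $s$ show that $P=w^{-\frac2{N-2}}$ is admissible. We integrate (\ref{eq:Obata}) and use (\ref{eq:beta}) to get $\int P^{1-N}\cB_N(P)\dm\le0$. Thus $P$ is constant, by Lemma \ref{L:key}.
\QED

\section{Proofs}
\label{S:proofs}

In this section $m=k-1$ and $N=\frac{2q}{q-2}$.

\paragraph{Proof of Theorem \ref{T:cyl}.}
Put $j=d-k+1$, $\alpha=k+a-1$, $\rmH=\rmH_{a,0}$, and write $y=\varrho\omega$ with $\omega\in\S^{m}$. As in \cite{MS}, we regard $(x,\varrho)$ as a point in the half-space model of the hyperbolic space $\HH^j$. Since $k+a>2$, functions supported away from $\{y=0\}$ are dense. The map $u\mapsto v=\varrho^{\rmH}u$ is an isomorphism onto $H^1(\HH^j\times\S^m)$, and
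\begin{gather*}
\ird|y|^a|\nabla u|^2dz=\int\limits_{\HH^j\times\S^m}\Big(|\nabla_{\HH}v|^2+|\nabla_\omega v|^2+\frac{(\alpha-1)^2-(j-1)^2}{4}v^2\Big),\\
\ird|y|^{a-1}|u|^qdz=\int\limits_{\HH^j\times\S^m}|v|^q .
\end{gather*}
Let $v^*(\cdot,\omega)$ be the symmetric decreasing rearrangement of $|v(\cdot,\omega)|$ about the point $(0,1)\in\HH^j$. This operation preserves the Lebesgue norms and does not increase $\int|\nabla_\HH v|^2$, see \cite{Bae}. It does not increase $\int|\nabla_\omega v|^2$ either, because it is a contraction in $L^2$ that commutes with the rotations of $\S^m$. Thus, to compute $M_a$ we can assume that $v$ depends only on $\omega$ and on the hyperbolic distance $r$ from $(0,1)$.

Define $\vt$ and $w$ by
$$
\sin^2\vt=\frac1{\cosh^2(r/2)}=\frac{4\varrho}{(1+\varrho)^2+|x|^2},\qquad u=U_a\,w(\vt,\omega).
$$
We have $\varrho^\rmH U_a=(s/2)^{2\rmH}$, $dr=-2d\vt/s$, $\sinh r=2c/s^2$ and
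\begin{equation}
\label{eq:Ua}
-\div(|y|^a\nabla U_a)=2\rmH\alpha\,|y|^{a-1}U_a^{q-1},\qquad 2\rmH\alpha=\frac{2\alpha}{q-2}.
\end{equation}
Therefore, with $I=\int_{\R^d}|y|^{a-1}U_a^qdz$,
\begin{equation}
\label{eq:reduced}
\begin{aligned}
\ird|y|^a|\nabla u|^2dz&=I\int\limits_\cM\Big(w_\vt^2+\frac{4|\nabla_\omega w|^2}{s^2}+\frac{2\alpha}{q-2}w^2\Big)\dm,\\
\ird|y|^{a-1}|u|^qdz&=I\int\limits_\cM|w|^q\dm ,
\end{aligned}
\end{equation}
where $d\mathfrak m$ is proportional to $s^{2\alpha-1}c^{j-1}d\vt d\omega$. We are in the setting of Section \ref{S:preliminary}, with
$$
\mu=4m,\qquad \kappa+\delta=2\alpha-1,\qquad \lambda'=2\alpha,\qquad N=2\alpha+2j-2>D+\delta .
$$
We still have to choose $\gamma$. Let $\gamma_a$ be the positive root of $\gamma_a(\gamma_a+2\alpha-2)=4m$, which is a decreasing function of $a$. The equality $2\alpha=4m+j\gamma_a$ holds exactly when $(j+1)\gamma_a^2+(4m-2)\gamma_a=4m$, that is,
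$$
\gamma_a=\frac{4m}{\sqrt{4dm+1}+2m-1},\qquad a=m+\frac{j\gamma_a}{2}=a_* .
$$
Hence $2\alpha\le4m+j\gamma_a$ if and only if $a\le a_*$.

\medskip
Let $a\le a_*$. If $\gamma_a\ge1$ we take $\gamma=1$ and $\kappa=2\alpha-1\in(2m-1,4m]$. Then (\ref{eq:standing}) and condition $i)$ in Lemma \ref{L:key} hold, and $\lambda=2\alpha-1+j>\lambda'$. If $\gamma_a<1$ we take $\gamma=\gamma_a$ and $\kappa=2\alpha-2+\gamma$. Then $\gamma\kappa=4m$, $\lambda=4m+j\gamma\ge\lambda'$ and
$$
\kappa\delta=\kappa-4m\le j\gamma-2+\gamma=(j-1)\gamma-2\delta ,
$$
which is condition $ii)$. In both cases Corollary \ref{C:sphere} and (\ref{eq:reduced}) show that $U_a$ is an extremal. By (\ref{eq:Ua}), $M_a=2\rmH\alpha\,I^{1-\frac2q}$. The stated value follows by computing $I$, integrating first in $x$ and then in $y$.

Now let $u$ be any extremal; up to a change of sign, it is positive outside $\{y=0\}$. Then $v^*$ is a multiple of $\varrho^\rmH U_a$ by Corollary \ref{C:sphere}, and the rearrangement cannot have decreased $\int|\nabla_\omega v|^2$. Thus $v$ does not depend on $\omega$. A multiple of $v$ is then a positive solution in $H^1(\HH^j)$ to
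$$
-\Delta_\HH v-\lambda_0v=v^{q-1},\qquad\text{with }\lambda_0<\frac{(j-1)^2}{4}\text{ and $q$ subcritical.}
$$
Any such solution is radial about some point, see \cite[Section 2]{MS}. A dilation and a translation in $x$ move this point to $(0,1)$. After that, Corollary \ref{C:sphere} applies to $u/U_a$, which is therefore constant.

\medskip
Let $a>a_*$. The function $\Psi=s^{\gamma_a}\omega_1\in H^1(\cM)$ is bounded and has zero mean. By the computation in (\ref{eq:power}), it is an eigenfunction with eigenvalue $4m+j\gamma_a<2\alpha$. For $w=1+t\Psi$, the quotient defined by (\ref{eq:reduced}) equals
$$
I^{1-\frac2q}\Big(\frac{2\alpha}{q-2}+t^2(4m+j\gamma_a-2\alpha)\int\limits_\cM\Psi^2\dm+o(t^2)\Big).
$$
Hence $U_a$ is not an extremal.

On the other hand, $U_a$ is optimal among the functions that are radial in $y$. Indeed, for such functions the value of $\mu$ plays no role, and Corollary \ref{C:sphere} can be used with $\gamma=1$ and $\mu=\kappa=2\alpha-1$. Thus no extremal is radial in $y$.
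\QED

\paragraph{Proof of Theorem \ref{T:mixed}.}
Put $\rmH=\rmH_{a,b}$, $t=\log|z|$ and $u=|z|^{-\rmH}v(t,\sigma)$. The two integrals in (\ref{eq:mixed}) become
$$
\int\limits_{\R\times\S^{d-1}}|v|^q\,|\Pi\sigma|^adtd\sigma,\qquad
\int\limits_{\R\times\S^{d-1}}\big(v_t^2+|\nabla_{\!\sigma}v|^2+\rmH^2v^2\big)|\Pi\sigma|^adtd\sigma .
$$
The exponent $q$ is subcritical, so minimizing sequences are compact up to translations in $t$, and extremals exist; see also \cite{CMN2}. Up to a factor, they are positive solutions to
\begin{equation}
\label{eq:cylinder}
-v_{tt}-|\Pi\sigma|^{-a}\div_\sigma(|\Pi\sigma|^a\nabla_{\!\sigma}v)+\rmH^2v=\frac q2\rmH^2v^{q-1}.
\end{equation}
The positive solutions of finite energy that depend only on $t$ are the translates of
$$
V(t)=(\cosh\alpha t)^{-\frac{N-2}{2}},\qquad\text{where now}\quad \alpha=\frac{q-2}{2}\rmH .
$$
The function $V$ corresponds to a multiple of $U_{a,b,q}$, and its quotient is the constant in the statement.

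\medskip
We first show that any positive extremal is radial in $x$. In terms of $\tilde u=|z|^{-b/2}u$, the two integrals are
$$
\ird|y|^a|z|^{q\rmH_{a,0}-d-a}\tilde u^q\,dz,\qquad
\ird|y|^a\Big(|\nabla\tilde u|^2-(\rmH_{a,0}^2-\rmH^2)\frac{\tilde u^2}{|z|^2}\Big)dz .
$$
Since $b\ge0$, Schwarz symmetrization in $x$ does not increase the second one. Since $q\rmH_{a,0}<d+a$, it strictly increases the first one, unless $\tilde u$ is already symmetric \cite[Theorem 3.4]{LL}. The claim follows.

Thus $v$ is a function on $\R\times\cM$, where $s=|\Pi\sigma|$, $\gamma$ is given by (\ref{eq:gamma}) and
$$
j=d-k,\qquad \mu=m,\qquad \kappa=\frac m\gamma,\qquad \kappa+\delta=k+a-1 .
$$
The spherical operator in (\ref{eq:cylinder}) is $\cL$. We have $\lambda=m+j\gamma$, so that (\ref{eq:FS}) reads
\begin{equation}
\label{eq:FS2}
(N-1)\alpha^2\le\lambda .
\end{equation}
From $\kappa\le m+a$ we get $m\delta\le\min\{a,m\}$. Hence $j\ge2$, and condition $iii)$ in Lemma \ref{L:key} holds. Notice also that $N>d+a>4$ and $N-1>D$.

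\medskip
We need some bounds on $v$. By local boundedness and the Harnack inequality, $v$ is locally bounded away from $0$ and tends to $0$ uniformly as $|t|\to\infty$. Comparison with combinations of exponential functions of $t$ then gives
$$
C^{-1}e^{-\rmH|t|}\le v\le Ce^{-\rmH|t|}.
$$
Equation (\ref{eq:cylinder}) is invariant under translations in $t$. The Caccioppoli and local boundedness estimates, applied to difference quotients, give first $|v_t|\le Ce^{-\rmH|t|}$ and then $|v_{tt}|\le Ce^{-\rmH|t|}$. By (\ref{eq:cylinder}), $\cL v$ satisfies the same bound. We can now use Lemma \ref{L:decay} for each $t$, followed by interior estimates on balls of radius comparable with $s$. We infer that
$$
P=(v/V)^{-\frac2{N-2}}
$$
is admissible for each $t$. In addition, $P$ and $1/P$ are bounded, and for any $\beta<\gamma$ the gradient and the Hessian of $P$ on $\R\times\cM$ are $O(s^{\beta-1})$ and $O(s^{\beta-2})$, uniformly in $t$.

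Next we follow \cite{DEL}, in a compactified form. Define $\theta\in(0,\pi)$ by $\cos\theta=-\tanh\alpha t$, and put $\f=\alpha\sin\theta$. The function $w=v/V$ solves (\ref{eq:EL}) with $\lambda'=N$, for the operator
$$
\hat\cL=\partial_\theta^2+(N-1)\cot\theta\,\partial_\theta+\f^{-2}\cL ,
$$
which is symmetric with respect to the measure $\sin^{N-1}\theta\,d\theta d\mathfrak m$. By (\ref{eq:warped}), the bracket in the right hand side of (\ref{eq:Obata}), written for $\hat\cL$, is equal to
\begin{multline}
\label{eq:DEL}
\frac{N-1}{N}\Big(P_{\theta\theta}-\cot\theta\,P_\theta-\frac{\cL P}{(N-1)\f^2}\Big)^2+\frac2{\f^2}\,\Gamma\big(P_\theta-\cot\theta\,P\big)\\
+\frac1{\f^4}\Big(\cB_{N-1}(P)+\frac{N-2}{N-1}\big(\lambda-(N-1)\alpha^2\big)\Gamma(P)\Big),
\end{multline}
where $\Gamma$ and $\cB_{N-1}$ act on $\cM$. The expression (\ref{eq:DEL}) is $O(s^{2\beta-4}\f^{-4})$, and the field $J$ is $O(s^{2\beta-3}\f^{-3})$. Thanks to (\ref{eq:beta}) and since $N>4$, the former is integrable, and the fluxes of $P^{1-N}J$ through $\{\vt=\eps\}$ and $\{\sin\theta=\eps\}$ vanish as $\eps\to0$. Thus the product of (\ref{eq:DEL}) and $P^{1-N}$ has zero integral.

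Assume (\ref{eq:FS2}). Then Lemma \ref{L:key}, with $\ell=M=N-1$, forces $P(\theta,\cdot)$ to be constant for every $\theta$. Hence $v$ depends only on $t$, and it is a translate of $V$.

\medskip
Finally, assume that (\ref{eq:FS2}) fails. The bounded function $\Psi=\sin\theta\,s^\gamma\omega_1$ has zero mean and finite energy. By (\ref{eq:power}),
$$
-\hat\cL\Psi=\Big(N-\frac{(N-1)\alpha^2-\lambda}{\f^2}\Big)\Psi ,
$$
so its Rayleigh quotient is smaller than $\lambda'=N$. As in the proof of Theorem \ref{T:cyl}, the function $V(1+\eps\Psi)$ has a smaller quotient than $V$ for small $\eps\ne0$. Since $V$ is optimal among the functions of $t$, no extremal is radial. The proof is complete.
\QED

\begin{thebibliography}{99}
\footnotesize

\bibitem{Bae}
A. Baernstein II, {\it Symmetrization in Analysis}, Cambridge University Press, 2019.

\bibitem{BVV}
M.-F. Bidaut-V\'eron, L. V\'eron, Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations, Invent. Math. 106 (1991), 489--539.

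\bibitem{CS}
L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, Comm. Partial Differential Equations 32 (2007), 1245--1260.

\bibitem{CMN}
G. Cora, R. Musina, A. I. Nazarov, Hardy type inequalities with mixed weights in cones, arXiv preprint (2023).

\bibitem{CMN2}
G. Cora, R. Musina, A. I. Nazarov, Hardy--Sobolev inequalities involving mixed radially and cylindrically symmetric weights, arXiv:2506.14618.

\bibitem{DEL}
J. Dolbeault, M. J. Esteban, M. Loss, Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces, Invent. Math. 206 (2016), 397--440.

\bibitem{FKS}
E. B. Fabes, C. E. Kenig, R. P. Serapioni, The local regularity of solutions of degenerate elliptic equations, Comm. Partial Differential Equations 7 (1982), 77--116.

\bibitem{FLZ}
S. Fan, G.-D. Li, J. Zhang, Symmetry and symmetry breaking for the general-$p$ Caffarelli--Kohn--Nirenberg inequality, arXiv:2611.38792.

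\bibitem{FS}
V. Felli, M. Schneider, Perturbation results of critical elliptic equations of Caffarelli--Kohn--Nirenberg type, J. Differential Equations 191 (2003), 121--142.

\bibitem{GM}
M. Gazzini, R. Musina, Hardy--Sobolev--Maz'ya inequalities: symmetry and breaking symmetry of extremal functions, Commun. Contemp. Math. 11 (2009), 993--1007.

\bibitem{GS}
B. Gidas, J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, Comm. Pure Appl. Math. 34 (1981), 525--598.

\bibitem{HKM}
J. Heinonen, T. Kilpel\"ainen, O. Martio, {\it Nonlinear Potential Theory of Degenerate Elliptic Equations}, Dover, 2006.

\bibitem{LL}
E. H. Lieb, M. Loss, {\it Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{LM}
D. Lin, X.-N. Ma, Best constant and extremal functions for a class Hardy--Sobolev--Maz'ya inequalities, arXiv:2412.09033.

\bibitem{MFS}
G. Mancini, I. Fabbri, K. Sandeep, Classification of solutions of a critical Hardy--Sobolev operator, J. Differential Equations 224 (2006), 258--276.

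\bibitem{MS}
G. Mancini, K. Sandeep, On a semilinear elliptic equation in $\HH^n$, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 635--671.

\bibitem{Ma}
V. Maz'ya, {\it Sobolev Spaces with Applications to Elliptic Partial Differential Equations}, 2nd ed., Springer, 2011.

\bibitem{Pa}
F. Pagliarin, A sharp monomial Caffarelli--Kohn--Nirenberg inequality, arXiv:2601.19359.

\bibitem{STV}
Y. Sire, S. Terracini, S. Vita, Liouville type theorems and regularity of solutions to degenerate or singular problems part I: even solutions, Comm. Partial Differential Equations 46 (2021), 310--361.

\end{thebibliography}

\end{document}
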